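\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\D}{\mathcal D}
\newcommand{\DP}{\mathcal D_{\mathbb P}}
\newcommand{\Dfin}{\mathcal D_{\mathrm{fin}}}
\newcommand{\Det}{\mathcal D_{\mathrm{et}}}
\newcommand{\M}{\mathcal M}
\newcommand{\ri}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\et}{\mathrm{et}}
\newcommand{\oc}{\mathrm{oc}}
\newcommand{\htimes}{\mathbin{\widehat\otimes}}
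\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\isoto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IHom}{\underline{Hom}}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cd}{cd}

\title{A 6-Functor Formalism for\\ $p$-Torsion Sheaves on v-Stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a 6-functor formalism for sheaves of $\Lambda$-modules on all small v-stacks, where $\Lambda$ is any ring killed by a positive integer, for instance $\Fp$. Its objects are the finitary v-sheaves which have the expected cohomology on the projective line. They include all étale sheaves and are stable under truncation, and smooth maps over $\Qp$ satisfy Poincaré duality. For coefficients prime to $p$ one recovers étale sheaves. For $\Lambda=\Fp$ we identify the overconvergent objects with the discrete $\varphi$-modules over $\ri^{+a}_X/\pi$, which extends Mann's Riemann--Hilbert embedding to an equivalence.
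\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Étale Cohomology with $p$-Torsion Coefficients}

Fix a prime $p$. For $\ell\ne p$, étale $\mathbb F_\ell$-sheaves on $p$-adic analytic spaces, and more generally on small v-stacks, admit six functors \cite{Hub96,Sch17}. For $\ell=p$ they do not: the $\Fp$-cohomology of a closed disc grows with the base field, so base-change fails.

The main theorem of Mann's thesis \cite[Theorem 1.2.4]{Man22} provides a substitute. On v-stacks with a pseudouniformizer $\pi$ he constructs six functors for solid almost $\ri^+_X/\pi$-modules, and also for $\varphi$-modules of this kind. His functor $f_!$ is defined for \emph{bdcs} maps, meaning maps which are $p$-bounded, locally compactifiable and representable in locally spatial diamonds \cite[Definition 3.6.9]{Man22}. All maps of rigid-analytic varieties are bdcs. Overconvergent étale $\Fp$-sheaves embed into the $\varphi$-modules \cite[Theorem 1.2.7]{Man22}. Mann deduces Poincaré duality for the $\Fp$-cohomology of proper smooth varieties, which Zavyalov \cite{Zav25} had proved by a method of Gabber.

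Since then, duality has been extended to Zariski-constructible coefficients \cite{LRZ24} and to certain partially proper varieties \cite{PY25}, and the 6-functor formalism has been lifted to solid sheaves on the Fargues--Fontaine curve \cite{ALBM24}. The coefficients of that formalism are again quasicoherent. For the study of $\Fp$-sheaves, Mann's quasicoherent coefficients have three drawbacks. His embedding is only defined on overconvergent sheaves. His categories have no natural $t$-structure. Finally, the embedding is far from being essentially surjective, and $f_!$ leaves its image.

We show that all three can be avoided. There is a 6-functor formalism whose objects are actual sheaves of $\Fp$-vector spaces, and its definition is the same for $\ell=p$ as for $\ell\ne p$.

\subsection{The 6-Functor Formalism}

Let $\Lambda$ be a commutative ring killed by a positive integer $n$. For a small v-stack $X$ over $\Spd\Qp$, let $g\colon P_X\to X$ be the base-change of $(\mathbb P^1_{\Qp})^\diamond$, and let $h=c_1(\ri(1))\in H^2(P_X,\Lambda(1))$.

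\begin{definition}\label{def:main}
Let $X$ be a small v-stack and let $F\in\D(X_v,\Lambda)$.
\begin{enumerate}[(a)]
\item $F$ is \emph{finitary} if $S\mapsto\Gamma(S,F)$ turns cofiltered limits of strictly totally disconnected spaces over $X$ into colimits.
\item If $X$ lies over $\Spd\Qp$, then $F$ satisfies the \emph{projective line formula} if
\[
(1,h)\colon F\oplus F(-1)[-2]\to g_*g^*F
\]
is an isomorphism.
\item For general $X$, we call $F$ \emph{$\mathbb P^1$-local} if it is finitary and its pullback to $X\times\Spd\Qp$ satisfies the projective line formula. These objects form a full subcategory $\DP(X,\Lambda)\subseteq\D(X_v,\Lambda)$.
\end{enumerate}
\end{definition}

The definition involves no pseudouniformizer, no almost mathematics and no condensed mathematics. Our main result is the following.

\begin{theorem}\label{thm:main}
The categories $\DP(X,\Lambda)$ carry a 6-functor formalism $(\htimes,\IHom,f^*,f_*,f_!,f^!)$ on all small v-stacks, with $f_!$ defined for all bdcs maps. In particular $f_!$ satisfies arbitrary base-change and the projection formula. Moreover:
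\begin{enumerate}
\item (Étale Sheaves) $\DP(X,\Lambda)$ is presentable, satisfies v-hyperdescent and contains all of $\Det(X,\Lambda)$. If $p\nmid n$ then $\DP(X,\Lambda)=\Det(X,\Lambda)$.
\item ($t$-Structure) $\DP(X,\Lambda)$ is stable under the truncation functors of $\D(X_v,\Lambda)$. Thus it has a $t$-structure for which all pullbacks are $t$-exact.
\item (Usual Operations) The functor $f^*$ is the pullback of v-sheaves. The functor $f_!$ is the pushforward of v-sheaves if $f$ is proper, and is left adjoint to $f^*$ if $f$ is étale. If $E$ is étale then $E\htimes F=E\otimes F$.
\item (Poincaré Duality) If $f$ is a smooth map of pure dimension $d$ of analytic adic spaces over $\Qp$, or any base-change of such a map, then $f^!=f^*(d)[2d]$.
\end{enumerate}
\end{theorem}

For quasicompact separated $f$ and étale $E$, part (iii) says that the value of $f_!E$ on a geometric point is the compactly supported cohomology of the fiber in Huber's sense. If $f\colon Y\to\Spa C$ is proper and smooth, with $C$ algebraically closed, then (iv) gives $\Gamma(Y,\Fp(d))[2d]=\Hom(f_*\Fp,\Fp)$. By the primitive comparison theorem $f_*\Fp$ is constant with finite cohomology, so we recover \cite[Theorem 1.1.1]{Man22}.

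A typical $\mathbb P^1$-local sheaf which is not étale is $\ri/\ri^{\circ\circ}$, formed with the structure sheaf in characteristic $p$. By Artin--Schreier theory it is a summand of $R^1f_*\Fp$ for the perfectoid disc. No enlargement smaller than ours would do: $\DP$ is v-locally generated under colimits by pushforwards of étale sheaves (Corollary~\ref{cor:minimal}).

Our second result compares $\DP$ with Mann's category. Call a finitary $F$ \emph{overconvergent} if $\Gamma(\Spa(C,C^+),F)\isoto\Gamma(\Spa(C,\ri_C),F)$ for all geometric points $\Spa(C,C^+)\to X$.

\begin{theorem}\label{thm:RH}
Let $X$ be an untilted small v-stack with a pseudouniformizer $\pi\mid p$. Mann's functor $-\otimes\ri^{+a}_X/\pi$ on $\Det(X,\Fp)^\oc$ extends to a symmetric monoidal colimit-preserving functor
\[
\RH\colon\DP(X,\Fp)\to\D^a_\square(\ri^+_X/\pi)^\varphi
\]
which commutes with pullback. It restricts to an equivalence
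\[
\DP(X,\Fp)^\oc\isoto\D^a_\square(\ri^+_X/\pi)^\varphi_\omega
\]
between all overconvergent objects and all discrete $\varphi$-modules.
\end{theorem}

In \cite[Theorem 1.2.7]{Man22} an equivalence is obtained for perfect objects. The inverse functor, from $\varphi$-modules to v-sheaves, is studied on particular classes of objects in \cite[\S5.5]{ALBM24}, using Ext computations that go back to Breen. Our proof does not use these computations. We make no claim about the essential image or the full faithfulness of $\RH$ beyond the overconvergent objects.

Several of our methods come from elsewhere. Regarding $p$-torsion cohomology as a sheaf on a big site goes back to Milne \cite{Mil76}. The same idea underlies the $\Qp$-dualities of \cite{ALBM24,CGN24}. Finitary sheaves and their automatic descent are taken from Scholze's theory of Berkovich motives \cite{Sch24} and from Heuer \cite{Heu22}. Scholze imposes invariance under the ball, which inverts $p$. Replacing homotopy invariance by a projective bundle formula is the idea of non-$\mathbb A^1$-invariant motivic homotopy theory \cite{AHI24}, for which six functors on schemes were recently constructed in \cite{Zha26}; see also \cite{Kip26} for formal schemes. The proof of duality on $\mathbb P^1$ by an explicit unit and counit follows \cite{Zav23,Sch24}.

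\subsection{Overview of the Paper}

Section~\ref{sec:fin} develops finitary sheaves in the v-topology. Section~\ref{sec:local} proves Theorem~\ref{thm:main}. The main difficulty there is to localize a tensor product of $\mathbb P^1$-local sheaves in a way that commutes with pullback. Duality on the projective line shows that the free sheaf on an étale $U\to(\mathbb P^1)^d$ has such a localization, namely the compactly supported cohomology of $U$, twisted and shifted by $2d$. These objects generate, which yields the tensor product. They are connective, which yields the $t$-structure. Section~\ref{sec:phi} proves Theorem~\ref{thm:RH}.

\subsection{Notation and Conventions}

Categories are $\infty$-categories, all functors (including $\Hom$ and $\Gamma$) are derived, and degrees are cohomological. We abbreviate ``strictly totally disconnected perfectoid space'' to \emph{std space}. Every std space admits a map to $\Spd\Qp$. A \emph{geometric point} is a space $\Spa(C,C^+)$ with $C$ algebraically closed and $C^+$ an open and bounded valuation subring. We write $\tw d=(d)[2d]$.

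All v-sites are formed with a cutoff cardinal as in \cite[\S4]{Sch17}, chosen large for the spaces at hand. By Remark~\ref{rmk:cutoff}, $\DP$ does not depend on it. The category $\D(X_v,\Lambda)$ is left-complete and satisfies v-hyperdescent. Unless stated otherwise, $\otimes$, $\IHom$, $f^*$ and $f_*$ denote the operations on these big categories, and $f_\natural$ is the left adjoint of $f^*$. Since $Y_v$ is a slice of $X_v$, all of them commute with arbitrary base-change. We use the definition of 6-functor formalisms in \cite[Definition A.5.7]{Man22}.

\section{Finitary Sheaves}\label{sec:fin}

In this section we study the full subcategory $\Dfin(X,\Lambda)\subseteq\D(X_v,\Lambda)$ of finitary objects. We first show that it behaves like a category of presheaves. Then we treat pushforward along proper maps.

\subsection{Automatic Descent}

We call a presheaf on the category of std spaces over $X$ \emph{finitary} if it turns finite disjoint unions into products and cofiltered limits into colimits. The following is a v-topological version of results in \cite{Heu22,Sch24}.

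\begin{proposition}\label{prop:descent}
Let $A$ be a finitary presheaf of $\Lambda$-modules on the std spaces over $X$.
\begin{enumerate}
\item $A$ is a v-sheaf, and $H^q(S,A)=0$ for $q>0$ and std $S$.
\item For a locally spatial diamond $Y$ over $X$, the restriction of $A$ to the quasi-pro-étale site of $Y$ comes from an étale sheaf $A_Y$, and $\Gamma(Y_v,A)=\Gamma(Y_\et,A_Y)$.
\item Let $Y=\varprojlim Y_i$ be a cofiltered limit of v-sheaves over a qcqs v-sheaf $Y_0\to X$. Assume that $Y_i\times_{Y_0}T$ is affinoid perfectoid for every std $T\to Y_0$. Then $H^q(Y,A)=\varinjlim H^q(Y_i,A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ be std over $X$. Quasicompact separated étale spaces over $T$ are std and their étale covers split, so $A$ defines an étale sheaf $A_T$. By \cite[Proposition 14.9]{Sch17} the pullback of $A_T$ is finitary, hence agrees with $A$ on all affinoid pro-étale spaces over $T$. Thus $A$ is a pro-étale sheaf and extends to the big pro-étale site of $X$. The sheaves $A_Y$ exist because being étale can be checked on a cover \cite[Theorem 14.12]{Sch17}. By \cite[Proposition 14.8]{Sch17}, $R(Y):=\Gamma(Y_\et,A_Y)$ is the pro-étale cohomology of $A$.

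Next let $Y=\varprojlim Y_i$ be a cofiltered limit of affinoid perfectoid spaces. The strict localization of $Y$ at a point is a geometric point, and it is the limit of the strict localizations of the $Y_i$ at the images of that point. Comparing stalks, we see that $A_Y$ is the colimit of the pullbacks of the $A_{Y_i}$. Hence $R(Y)=\varinjlim R(Y_i)$ by \cite[Proposition 14.9]{Sch17}.

Now let $Y'\to Y$ be a v-cover of affinoid perfectoid spaces. Finite subsets of $\ri^+(Y')$ define maps from $Y'$ to balls over $Y$, and $Y'$ is the cofiltered limit of the rational subsets $Y'_i$ of these balls which contain its image. Each $Y'_i\to Y$ is surjective. A rational subset of a ball which surjects onto a geometric point has a section \cite[Lemma 9.5]{Sch17}. After a small perturbation of its coordinates, such a section extends to an étale neighborhood. So $Y_i'\to Y$ has sections étale locally, and $R$ descends along it. Filtered colimits commute with totalizations in $\D^{\ge0}(\Lambda)$, so $R$ descends along $Y'\to Y$.

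Thus $R$ is a v-sheaf with values in $\D^{\ge0}(\Lambda)$ which equals $A$ on std spaces. This proves (i) and (ii). For (iii), choose a hypercover of $Y_0$ by std spaces, base-change it to the $Y_i$, and apply the affinoid case.
\end{proof}

We call the sheaves of Proposition~\ref{prop:descent} \emph{finitary sheaves}.

\begin{corollary}\label{cor:fin}
Let $X$ be a small v-stack.
\begin{enumerate}
\item $F\in\D(X_v,\Lambda)$ is finitary if and only if all its cohomology sheaves $\mathcal H^q(F)$ are. In this case $H^q(S,F)=\mathcal H^q(F)(S)$ for std $S$. A finitary sheaf which vanishes on all geometric points is zero.
\item $\Dfin(X,\Lambda)$ is presentable, contains $\Det(X,\Lambda)$, and is stable under colimits, tensor products and pullbacks. For std $S$ the functor $\Gamma(S,-)$ on $\Dfin(X,\Lambda)$ preserves colimits, and
\[
\Gamma(S,F\otimes G)=\Gamma(S,F)\otimes_{\Gamma(S,\Lambda)}\Gamma(S,G).
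\]
\item Being finitary can be checked on a v-cover of $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The cohomology presheaves of a finitary $\D(\Lambda)$-valued presheaf are sheaves without higher cohomology on std spaces. Together with left-completeness this gives the first two claims of (i). It also shows that such a presheaf agrees with its hypersheafification on std spaces. For the last claim of (i), note that $A(S)$ is the group of sections of a sheaf on $\pi_0(S)$ whose stalks are the values of $A$ on the connected components of $S$.

So $\Dfin(X,\Lambda)$ is the category of finitary presheaves. Inside all presheaves it is cut out by asking that a set of transformations between colimit-preserving functors be isomorphisms. Hence it is presentable and its colimits are computed pointwise. The displayed formula defines a finitary presheaf whose sheafification is $F\otimes G$. Étale sheaves are finitary by \cite[Proposition 14.9]{Sch17}. This proves (ii).

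For (iii) it suffices to treat a sheaf $A$. Given a limit $S=\varprojlim S_i$ of std spaces over $S_0$, choose a std cover $T\to S_0$ on which $A$ is finitary. Apply Proposition~\ref{prop:descent}(iii) to the terms of the Čech nerves of $T\times_{S_0}S_i\to S_i$, and totalize.
\end{proof}

\subsection{Bounded Morphisms}

One case of proper base-change survives for $p$-torsion coefficients. The argument is the one in \cite[\S19]{Sch17}.

\begin{lemma}\label{lem:ZR}
Let $S=\Spa(C,C^+)$ be a geometric point, $Z\to S$ a proper map and $A$ a finitary sheaf on $Z$. Suppose that $A(z)=0$ for every geometric point $z\to Z$ which surjects onto $S$. Then $\Gamma(Z,A)=0$.
\end{lemma}

\begin{proof}
We show $H^q(Z,A)=0$ for all $Z$ and $A$ by induction on $q$. Choose a std cover $T\to Z$. It extends to the relative compactification $\overline T^{/S}$, which is affinoid perfectoid \cite[\S18]{Sch17}. All terms of the Čech nerve of $\overline T^{/S}\to Z$ are proper over $S$. By induction, $H^q(Z,A)$ therefore injects into $H^q(\overline T^{/S},A)$. Proposition~\ref{prop:descent}(iii) lets us pass to a connected component, that is, to the compactification $W$ over $S$ of a geometric point $\Spa(C',\ri_{C'})$.

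Étale maps to $W$ are local isomorphisms, so $H^q(W,A)=H^q(|W|,A_W)$. The space $|W|$ is the Zariski--Riemann space of valuation rings of the residue field $k'$ of $C'$ which contain $V=C^+/\mm_C$. A torsion sheaf on this space whose stalks over the closed point of $\operatorname{Spec}V$ vanish has no cohomology. This is \cite[Lemma 19.4]{Sch17}, a consequence of proper base-change for schemes. By assumption $A_W$ is such a sheaf.
\end{proof}

\begin{definition}
Let $f\colon Y\to X$ be a quasicompact separated map of small v-stacks. A \emph{compactified fiber} of $f$ over $x=\Spa(C,\ri_C)\to X$ is the relative compactification of $Y_x$ over $\Spa(C,C^+)$, for any choice of $C^+$. We call $f$ \emph{bounded} if for every std $S\to X$ there is an $N$ with the following property: $H^q(Z,A)=0$ for all $q>N$, all compactified fibers $Z$ over geometric points $x\to S$, and all finitary sheaves $A$ on $Z$.
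\end{definition}

\begin{lemma}\label{lem:bounded}
\begin{enumerate}
\item If $f\colon Y\to X$ is qcqs and $A$ is a finitary sheaf on $Y$, then $R^qf_*A$ is finitary, with value $H^q(Y_S,A)$ on a std space $S$.
\item If $f$ is proper and bounded, then $f_*$ restricts to a colimit-preserving functor $\Dfin(Y,\Lambda)\to\Dfin(X,\Lambda)$.
\item Quasicompact injections are bounded. Bounded maps are stable under base-change, relative compactification and composition. If $f$ and $f\circ f'$ are bounded, then so is $f'$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:descent} the presheaf $S\mapsto H^q(Y_S,A)$ is finitary, hence a sheaf. This proves (i).

In (ii) we may assume that $X$ is std. The fibers of $f$ over geometric points are compactified fibers, so $R^qf_*$ vanishes on finitary sheaves for $q>N$. By left-completeness we get a convergent spectral sequence $R^af_*\mathcal H^b(F)\Rightarrow R^{a+b}f_*F$ with finitely many nonzero columns. Each $R^af_*$ preserves direct sums because $f$ is qcqs. This proves (ii).

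In (iii) only the last two claims need proof. By (i) the cohomology of a compactified fiber injects into the cohomology of its base-change along a surjection of geometric points. Hence a bounded map has a uniform bound over any quasicompact base. The map from a compactified fiber of $f\circ f'$ over $S$ to the corresponding one of $f$ is proper, and its fibers are compactified fibers of $f'$ over the quasicompact space $Y_S$. So bounds add under composition, by the Leray spectral sequence. Finally, if $f$ is separated, then the compactified fibers of $f'$ are closed in those of $f\circ f'$, and pushforward along a closed immersion is exact on finitary sheaves.
\end{proof}

\begin{proposition}\label{prop:bdcs}
Every quasicompact separated bdcs map is bounded.
\end{proposition}

\begin{proof}
Let $f\colon Y\to S$ be such a map with $S$ std. Then $Y$ is a spatial diamond and $d=\operatorname{dim.trg}f$ is finite. We use the following facts from \cite[\S21]{Sch17}. For $x=\Spa(C,\ri_C)\to S$ the space $|Y_x|$ has dimension $\le d$. Each of its maximal points has the form $y=\Spa(C',\ri_{C'})/G_y$ with $G_y$ profinite, and $\cd_\ell G_y\le d$ for $\ell\ne p$. We also use that the cohomological dimension of a spectral space is at most its Krull dimension \cite{Schd92}.

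We first bound $\cd_pG_y$ independently of $x$ and $y$. It is enough to do this along an arbitrary sequence $(x_m,y_m)$. The $x_m$ are open and closed in the affinoid perfectoid space over $S$ with ring of integral elements $\prod_m\ri_{C_m}$. Choose a pro-étale std cover $S'$ of that space and lift the $x_m$ to it. We get quasicompact injections $i_m\colon y_m\to Y_{S'}$.

Since $f$ is $p$-bounded, \cite[Lemma 3.5.7]{Man22} gives an $N$ such that $\Gamma(Y_{S'},E\otimes\ri^{+a}/\pi)$ lies in degrees $\le N$ for all overconvergent étale $\Fp$-sheaves $E$. By \cite[Theorem 3.9.23]{Man22} one recovers $\Gamma(Y_{S'},E)$ from this complex by taking almost elements and then $\varphi$-invariants. Each of these steps has cohomological dimension $\le1$. Now take $E=i_{m*}V$ for a discrete $\Fp[G_{y_m}]$-module $V$. The functor $i_{m*}$ is exact and preserves overconvergence \cite[Lemma 3.9.18]{Man22}, so $\cd_pG_{y_m}\le N+2$. Hence there is an $e$ with $\cd_\ell G_y\le e$ for all $x$, $y$ and $\ell$.

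Let $Z$ be a compactified fiber over $x$ and $A$ a finitary sheaf on $Z$. We claim that $H^q(Z,A)=0$ for $q>2d+e$; compare \cite[\S22]{Sch17}. Let $T$ be the maximal Hausdorff quotient of $|Y_x|$. Its points are the maximal points of $Y_x$, and pullback from $T$ to $|Y_x|$ preserves cohomology \cite[\S13]{Sch17}. So $T$ has cohomological dimension $\le d$. The map from $Y_x$ to $T$ extends to $Z$, because continuous maps to $T$ depend only on rank one points.

By the Leray spectral sequence and Proposition~\ref{prop:descent}(iii), applied to closed neighborhoods in $T$, it suffices to bound the cohomological dimension of the fiber $Z_y$ over $y\in T$ by $d+e$. This fiber is proper over $\Spa(C,C^+)$ and has the same rank one points as $y$. Hence $Z_y=W/G_y$ with $W$ as in the proof of Lemma~\ref{lem:ZR}. By that lemma, $H^b(W,A)$ is the cohomology of $A_W$ on the closed fiber of $|W|$. The dimension of that fiber is at most the transcendence degree of the residue field extension of $C'/C$, which is at most $d$. The claim now follows from the spectral sequence $H^a(G_y,H^b(W,A))\Rightarrow H^{a+b}(Z_y,A)$, in which the $G_y$-modules are discrete by Proposition~\ref{prop:descent}(iii).
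\end{proof}

\begin{proposition}\label{prop:etproj}
Let $f\colon Y\to X$ be proper and bounded, $E\in\Det(X,\Lambda)$ and $F\in\Dfin(Y,\Lambda)$. Then $E\otimes f_*F\isoto f_*(f^*E\otimes F)$.
\end{proposition}

\begin{proof}
Both sides are finitary, so we may assume that $X$ is a geometric point and compare global sections. Both sides preserve colimits in $E$, so we may take $E=j_\natural\Lambda$ for a quasicompact open $j\colon U\to X$. The case $U=X$ is trivial. If $U\ne X$ then $\Gamma(X,E)=0$, so the left side has no sections. Neither has the right side, by Lemma~\ref{lem:ZR} applied to the cohomology sheaves of $f^*E\otimes F$.
\end{proof}

\section{$\mathbb P^1$-Local Sheaves}\label{sec:local}

This section proves Theorem~\ref{thm:main}. After recording the elementary stability properties of $\DP$, we prove duality on the projective line. The $t$-structure, the tensor product and the six functors are then deduced from it.

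\subsection{Basic Properties}

We need two results of Huber, both valid for $p$-torsion coefficients. Let $S$ be a geometric point over $\Qp$. Then $P_S$ has étale cohomological dimension $\le2$ for torsion sheaves \cite[Proposition 5.5.8]{Hub96}. Moreover, by comparison with the algebraic projective line \cite[Theorem 3.7.2]{Hub96}, the classes $1$ and $h$ identify $\Gamma(P_S,\Lambda)$ with $\Lambda\oplus\Lambda\tw{-1}$. Thus $g\colon P_X\to X$ is proper and bounded with bound $2$, and $\Lambda$ satisfies the projective line formula.

If $X$ lies over $\Spd\Qp$, then the objects of $\DP(X,\Lambda)$ satisfy the projective line formula on $X$ itself, by pullback along the graph $X\to X\times\Spd\Qp$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\DP(X,\Lambda)$ is presentable and stable under colimits and pullbacks. Membership can be checked on a v-cover, so $\DP(-,\Lambda)$ satisfies v-hyperdescent.
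\item $\DP(X,\Lambda)$ contains $\Det(X,\Lambda)$ and is stable under tensoring with its objects.
\item $\DP$ is preserved by $f_*$ for proper bounded $f$, and by $j_\natural$ for étale $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounded}, $\DP(X,\Lambda)$ is the kernel of a colimit-preserving functor $\Dfin(X,\Lambda)\to\Dfin(X\times\Spd\Qp,\Lambda)$ which commutes with pullback. With Corollary~\ref{cor:fin} this gives (i). Part (ii) follows from Proposition~\ref{prop:etproj} for $g$.

Any pushforward commutes with $g^*$, $g_*$ and cup product with $h$, so it preserves the projective line formula. This settles the case of $f_*$. If $j$ is a quasicompact open immersion, then $j_*$ preserves finitary objects, because $j$ pulls std spaces back to std spaces. So $j_\natural F=j_\natural\Lambda\otimes j_*F$ is $\mathbb P^1$-local by (ii). For general étale $j\colon U\to X$ we may assume that $X$ is std. Then $j$ is a local isomorphism. Hence $F$ is an iterated colimit of extensions by zero of restrictions $F|_V$, where $V\subseteq U$ is quasicompact open and embeds into $X$. We conclude by the previous case.
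\end{proof}

\subsection{Duality on the Projective Line}

Let $X$ lie over $\Spd\Qp$ and put $P=P_X$. Denote by $p_1,p_2\colon P\times_XP\to P$ the projections and by $\Delta$ the diagonal.

If $K$ satisfies the projective line formula, then $g_*g^*K\tw1=K\tw1\oplus K$. Let $\tr_K\colon g_*g^*K\tw1\to K$ be the projection to the second summand. It is natural in $K$. By definition, for every $e\in H^2(X,\Lambda(1))$ the composite
\begin{equation}\label{eq:degree}
K\to g_*g^*K\xrightarrow{h+g^*e}g_*g^*K\tw1\xrightarrow{\tr_K}K
\end{equation}
is the identity.

Kummer theory gives the class of the diagonal, $\delta\colon\Delta_*\Lambda\to\Lambda\tw1$. Its composite with $\Lambda\to\Delta_*\Lambda$ is $c_1(\ri(\Delta))=p_1^*h+p_2^*h$. For finitary $A$ on $P\times_XP$ we have
\begin{equation}\label{eq:diag}
\Delta_*\Lambda\otimes A\isoto\Delta_*\Delta^*A,
\end{equation}
because both sides are finitary and a geometric point either factors through $\Delta$ or misses it. So $\delta$ induces a natural map $\gamma_A\colon\Delta_*\Delta^*A\to A\tw1$. For finitary $F$ on $P$ we define
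\[
u_F=p_{1*}\gamma_{p_2^*F}\colon F\to p_{1*}p_2^*F\tw1=g^*g_*F\tw1 .
\]

\begin{lemma}\label{lem:triangle}
For $H\in\DP(X,\Lambda)$ and $F\in\DP(P,\Lambda)$ we have
\[
g^*\tr_H\circ\,u_{g^*H}=\id,\qquad \tr_{g_*F}\circ\,g_*u_F=\id .
\]
\end{lemma}

\begin{proof}
Regard $p_i$ as the projective line over $P$, with its class $h$ coming from the other factor. We claim that
\begin{equation}\label{eq:section}
F=p_{i*}\Delta_*\Delta^*p_i^*F\xrightarrow{p_{i*}\gamma}p_{i*}p_i^*F\tw1\xrightarrow{\tr}F
\end{equation}
is the identity. Precompose with $F\to p_{i*}p_i^*F\to p_{i*}\Delta_*\Delta^*p_i^*F$, which is the identity. The result is \eqref{eq:degree} for the class $p_1^*h+p_2^*h$, and this proves the claim.

Taking $i=1$ and $F=g^*H$ gives the first formula. For the second, use
\[
g_*g^*g_*F=g_*p_{1*}p_2^*F=g_*p_{2*}p_2^*F .
\]
The decomposition of the left side is given by the unit and by cup product with $p_1^*h$. Hence it is $g_*$ of the decomposition of $p_{2*}p_2^*F$. So $\tr_{g_*F}\circ\,g_*u_F$ is $g_*$ of \eqref{eq:section} for $i=2$.
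\end{proof}

The lemma says that $g_*\tw1$ is left adjoint to $g^*$ on $\DP$. We need a version with a parameter $G$, in which the tensor products need not be $\mathbb P^1$-local.

\begin{proposition}\label{prop:duality}
Let $F\in\DP(P,\Lambda)$, $G\in\Dfin(X,\Lambda)$ and $H\in\DP(X,\Lambda)$. Let $\rho\colon g_*F\otimes G\to g_*(F\otimes g^*G)$ be the natural map. Then
\[
\alpha\colon\Hom(F\otimes g^*G,g^*H)\to\Hom(g_*F\tw1\otimes G,H),\qquad a\mapsto\tr_H\circ\,(g_*a\circ\rho)\tw1,
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Since we may shift $H$, it is enough to consider homotopy classes of maps. Put $\beta(b)=g^*b\circ(u_F\otimes\id)$.

The object $F\otimes g^*G$ is finitary, and $g^*\rho\circ(u_F\otimes\id)=u_{F\otimes g^*G}$ by construction. Naturality of $u$ and Lemma~\ref{lem:triangle} give
\[
\beta\alpha(a)=g^*\tr_H\circ\,u_{g^*H}\circ a=a .
\]

For the other composite put $K=\IHom(G,H)$. This need not be finitary, but it satisfies the projective line formula because $g_*g^*K=\IHom(G,g_*g^*H)$. View $b$ as a map $g_*F\tw1\to K$. Omitting twists, naturality of the trace and Lemma~\ref{lem:triangle} give
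\[
\alpha\beta(b)=\tr_K\circ\,g_*g^*b\circ g_*u_F=b\circ\tr_{g_*F}\circ\,g_*u_F=b .\qedhere
\]
\end{proof}

From now on $g$ also denotes the projection $P_X^d\to X$ from the $d$-fold fiber product. Applying the proposition $d$ times, we obtain the following.

\begin{corollary}\label{cor:duality}
For $F\in\DP(P_X^d,\Lambda)$, $G\in\Dfin(X,\Lambda)$ and $H\in\DP(X,\Lambda)$, the iterated trace induces an isomorphism
\[
\Hom(F\otimes g^*G,g^*H)\isoto\Hom(g_*F\tw d\otimes G,H).
\]
\end{corollary}

\subsection{Generators and the $t$-Structure}

Let $S$ be a std space over $\Spd\Qp$. For $d\ge0$ and a quasicompact separated étale map $j\colon U\to P_S^d$ we put
\[
M(U)=g_*j_\natural\Lambda\tw d\in\DP(S,\Lambda).
\]
Let $\Lambda[U]$ be the free v-sheaf on $U$. By Corollary~\ref{cor:duality} there is a map $\Lambda[U]\to M(U)$, compatible with base-change, which induces
\begin{equation}\label{eq:rep}
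\Hom(M(U),H)=\Gamma(U,H)\qquad\text{for }H\in\DP(S,\Lambda).
\end{equation}

\begin{theorem}\label{thm:t}
\begin{enumerate}
\item The $M(U)$ are compact generators of $\DP(S,\Lambda)$.
\item For every small v-stack $X$, the category $\DP(X,\Lambda)$ is stable under the truncation functors of $\D(X_v,\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
On finitary sheaves, $g_*$ has cohomological dimension $\le2d$. The functor $j_*$ is exact on them, as $j$ pulls std spaces back to std spaces. Hence $M(U)$ lies in degrees $\le0$, and $U$ has cohomological dimension $\le2d$ for finitary sheaves. In particular $\Gamma(U,-)$ preserves colimits of finitary objects, so $M(U)$ is compact.

Let $H$ be finitary with $\Gamma(U,H)\in\D^{\ge1}$ for all $U$. We claim that $H\in\D^{\ge1}$. A strict localization $x$ of $P_S^d$ is a cofiltered limit of spaces $U$. Proposition~\ref{prop:descent}(iii) and the uniform bound $2d$ give $\Gamma(x,H)\in\D^{\ge1}$. Now let $x\to S$ be any geometric point, with untilt $\Spa(C^\sharp,C^{\sharp+})$. A finite subset $I\subseteq C^\sharp$ defines a map $x\to P_S^I$, which factors through a strict localization $x_I$. We have $x=\varprojlim_Ix_I$, so again $\Gamma(x,H)\in\D^{\ge1}$. The claim follows from Corollary~\ref{cor:fin}. Applied to all shifts of $H$, it proves (i).

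Part (ii) is v-local, so let $X=S$. By \cite[Proposition 1.4.4.11]{Lur17}, the $M(U)$ generate, under colimits and extensions, the connective part of a $t$-structure on $\DP(S,\Lambda)$. Let $H'\to H\to H''$ be the truncation triangle of an object $H$ for this $t$-structure. Then $H'\in\D^{\le0}(S_v,\Lambda)$, because this holds for the $M(U)$. Also $H''\in\D^{\ge1}(S_v,\Lambda)$, by \eqref{eq:rep} and the claim. So the triangle is the usual truncation triangle.
\end{proof}

\begin{corollary}\label{cor:minimal}
\begin{enumerate}
\item Let $\D'(X)\subseteq\D(X_v,\Lambda)$ be full stable subcategories which are closed under colimits and contain $\Det(X,\Lambda)$. Assume that membership is v-local and is preserved by pushforward along $P_X\to X$. Then $\DP(X,\Lambda)\subseteq\D'(X)$.
\item If $p\nmid n$, then $\DP(X,\Lambda)=\Det(X,\Lambda)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), $\D'(S)$ contains all $M(U)$. In (ii), the $M(U)$ are étale by qcqs base-change \cite[Proposition 17.6]{Sch17}.
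\end{proof}

Conversely, the projective line formula is just the projection formula $g_*\Lambda\otimes F\isoto g_*g^*F$. So $\DP$ is the only system of categories of finitary objects as in (i) which is stable under pullback and satisfies this instance of the projection formula.

\begin{remark}\label{rmk:cutoff}
Restriction from a larger to a smaller cutoff cardinal preserves colimits, the objects $M(U)$ and the functors $\Gamma(U,-)$. By \eqref{eq:rep} and Theorem~\ref{thm:t} it is an equivalence on $\DP(S,\Lambda)$, hence by descent on $\DP(X,\Lambda)$.
\end{remark}

\subsection{The Tensor Product}

\begin{definition}
An object $A\in\D(X_v,\Lambda)$ is \emph{negligible} if $\Hom(A|_Y,H)=0$ for all $Y\to X$ and all $H\in\DP(Y,\Lambda)$. A \emph{localization} of $A$ is a map $A\to LA$ with $LA\in\DP(X,\Lambda)$ whose fiber is negligible.
\end{definition}

Equivalently, $A$ is negligible if all $\IHom(A|_Y,H)$ vanish. So negligibility is v-local, and the negligible objects form a tensor ideal which is stable under colimits, pullbacks and the functors $f_\natural$.

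A localization is initial among the maps from $A$ to $\DP(X,\Lambda)$, so it is unique up to contractible choice. It is also preserved by pullback. Hence localizations glue: if one exists on a v-cover, it exists on $X$. Let $\mathcal A(X)\subseteq\D(X_v,\Lambda)$ be the full subcategory of objects admitting a localization. It is stable under shifts and colimits, because the negligible objects and $\DP(X,\Lambda)$ are. For example, $\Lambda[U]\to M(U)$ is a localization.

\begin{proposition}\label{prop:tensor}
\begin{enumerate}
\item Let $X$ lie over $\Spd\Qp$. For $E\in\Det(P_X^d,\Lambda)$ and $G\in\DP(X,\Lambda)$, the map $g_*E\otimes G\to g_*(E\otimes g^*G)$ is a localization.
\item For every $X$, the category $\mathcal A(X)$ is stable under $\otimes$. The formula $F\htimes G=L(F\otimes G)$ makes $\DP(X,\Lambda)$ presentably symmetric monoidal, functorially for pullback.
\end{enumerate}
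\end{proposition}

\begin{proof}
In (i), both $E\otimes g^*G$ and its pushforward are $\mathbb P^1$-local by Lemma~\ref{lem:basic}. Apply Corollary~\ref{cor:duality} to the pairs $(E,G)$ and $(E\otimes g^*G,\Lambda)$. It shows that the given map becomes an isomorphism under $\Hom(-,H)$ for all $H\in\DP(X,\Lambda)$. The same holds after any base-change.

For (ii), we first show that $F\otimes G\in\mathcal A(X)$ for $F,G\in\DP(X,\Lambda)$. This is v-local and stable under colimits in $F$. By Theorem~\ref{thm:t} we may take $X=S$ and $F=M(U)$, where it follows from (i). For general $A,B\in\mathcal A(X)$, the composite $A\otimes B\to LA\otimes LB\to L(LA\otimes LB)$ is then a localization.

Thus $\DP(X,\Lambda)$ is obtained from the symmetric monoidal category $\mathcal A(X)$ by inverting the maps with negligible fiber. These maps are stable under tensor products and pullbacks. The universal property of monoidal localizations \cite[Proposition 4.1.7.4]{Lur17} yields the functorial symmetric monoidal structure. It preserves colimits in each variable because $L$ preserves colimits.
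\end{proof}

By Lemma~\ref{lem:basic} we have $E\htimes F=E\otimes F$ for étale $E$.

\subsection{The Six Functors}

\begin{proposition}\label{prop:compat}
\begin{enumerate}
\item For étale $j$, the functor $j_\natural$ on $\DP$ is left adjoint to $j^*$ and satisfies base-change and the projection formula for $\htimes$.
\item For proper bounded $f\colon Y\to X$, the functor $f_*$ on $\DP$ is right adjoint to $f^*$, preserves colimits, and satisfies base-change and the projection formula for $\htimes$.
\item Let $f$ be as in (ii) and $j\colon U\to X$ an open immersion, with base-changes $f'$ and $j'$. Then $j_\natural f'_*\isoto f_*j'_\natural$ on $\DP$.
\end{enumerate}
\end{proposition}

\begin{proof}
The adjunctions and base-change are inherited from the big categories, and preservation of colimits is Lemma~\ref{lem:bounded}. The functor $j_\natural$ preserves localizations, so its projection formula for $\htimes$ follows from the one for $\otimes$.

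We now show that $f_*F\htimes G\to f_*(F\htimes f^*G)$ is an isomorphism. This is v-local on $X$ and stable under colimits in $G$. So we may assume that $X$ is std over $\Spd\Qp$ and that $G=g_*E$ with $E\in\Det(P^d_X,\Lambda)$. Let $\tilde g\colon P_Y^d\to Y$ and $\tilde f\colon P_Y^d\to P_X^d$ be the base-changes. The external cup product factors as
\[
f_*F\otimes g_*E\to g_*(g^*f_*F\otimes E)=g_*(\tilde f_*\tilde g^*F\otimes E)\isoto g_*\tilde f_*(\tilde g^*F\otimes\tilde f^*E).
\]
The first map is a localization by Proposition~\ref{prop:tensor}(i), and the last one is an isomorphism by Proposition~\ref{prop:etproj}. The same cup product also factors as
\[
f_*F\otimes g_*E\to f_*(F\otimes\tilde g_*\tilde f^*E)\to f_*\tilde g_*(\tilde g^*F\otimes\tilde f^*E)=f_*(F\htimes f^*G),
\]
where the equality is Proposition~\ref{prop:tensor}(i) on $Y$. So the natural map $f_*F\otimes G\to f_*(F\htimes f^*G)$ is a localization, as required.

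The map in (iii) is an isomorphism over $U$, so it suffices to see that its target lies in the image of $j_\natural$. By Proposition~\ref{prop:etproj},
\[
f_*j'_\natural F=f_*(f^*j_\natural\Lambda\otimes j'_\natural F)=j_\natural\Lambda\otimes f_*j'_\natural F .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except (iv)]
Let $\mathcal E$ be the class of quasicompact, compactifiable and bounded maps. Let $\mathcal I$ be the quasicompact open immersions and $\mathcal P$ the proper bounded maps. By Lemma~\ref{lem:bounded}(iii) these classes are stable under composition and base-change, and $\mathcal I$ and $\mathcal P$ satisfy cancellation. Every map in $\mathcal E$ factors through its relative compactification as a map in $\mathcal I$ followed by a map in $\mathcal P$.

In this situation \cite[Proposition A.5.10]{Man22} produces a 6-functor formalism on $\mathcal E$ from the three statements of Proposition~\ref{prop:compat}, with $j_!=j_\natural$ on $\mathcal I$ and $f_!=f_*$ on $\mathcal P$. The right adjoints of $\htimes$, $f^*$ and $f_!$ exist by presentability.

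By Proposition~\ref{prop:bdcs}, $\mathcal E$ contains all quasicompact compactifiable bdcs maps. We restrict to these maps and then extend to all bdcs maps as in steps 1 and 2 of the proof of \cite[Theorem 3.6.12]{Man22}. These steps are formal applications of \cite[Propositions A.5.12, A.5.14, A.5.16]{Man22}. Of the coefficient categories they use only presentability, v-descent and $j^!=j^*$ for open immersions. Item (a) of that proof, together with Proposition~\ref{prop:compat}(i), then gives $j_!=j_\natural$ for all étale $j$.

Parts (i)--(iii) now follow from Lemma~\ref{lem:basic}, Theorem~\ref{thm:t} and Corollary~\ref{cor:minimal}.
\end{proof}

\subsection{Poincaré Duality}

It remains to pass from the projective line to arbitrary smooth maps. These are bdcs by \cite[Proposition 3.5.14]{Man22}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iv)]
Let $f\colon Y\to X$ be smooth of pure dimension $d$. A \emph{chart} is an open $U\subseteq Y$ with an étale $X$-map $c\colon U\to\mathbb A^d_X\subseteq P_X^d$. Charts cover $Y$. For $f_U=g\circ c$ consider
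\[
f_{U!}f_U^*H\tw d=g_*c_\natural c^*g^*H\tw d\to g_*g^*H\tw d\xrightarrow{\tr}H .
\]
By Corollary~\ref{cor:duality} and $c^!=c^*$, its adjoint $t_c\colon f_U^*H\tw d\to f_U^!H$ is an isomorphism. The displayed map commutes with shrinking $U$ and with base-change in $X$. Under the projection formula, it is the map for $H=\Lambda$ tensored with $H$.

It follows that $f^!\Lambda\htimes f^*H\isoto f^!H$, also after any base-change. It also follows that $f^!\Lambda$ commutes with base-change and is concentrated in degree $-2d$. We only have to show that the isomorphisms $t_c\colon\Lambda\tw d\to(f^!\Lambda)|_U$ glue.

For two charts $c,c'$ on the same $U$, the ratio $r=t_c^{-1}t_{c'}$ is a locally constant function $|U|\to\Lambda^\times$. To prove $r=1$ we may assume that $X=\Spa(C,\ri_C)$ and evaluate at a classical point $y\in U$. Consider the family $c_s=(1-s)c+sc'$ for $s\in\mathbb A^1$. Let $V\subseteq U\times\mathbb A^1$ be the open locus where its relative Jacobian is invertible. Then $c$ and $c_s$ are two charts of $V\to\mathbb A^1$. Their ratio is locally constant on $V$, equal to $1$ on $U\times\{0\}$ and equal to $r$ on $U\times\{1\}$. The Jacobian determinant at $y$ is a nonzero polynomial in $s$, so $V\cap(\{y\}\times\mathbb A^1)$ is connected. Hence $r(y)=1$.
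\end{proof}

\section{$\varphi$-Modules}\label{sec:phi}

This section proves Theorem~\ref{thm:RH}. We first define a functor from $\varphi$-modules to $\mathbb P^1$-local sheaves, and then obtain $\RH$ as its left adjoint.

Let $X$ and $\pi$ be as in the theorem. We write $\M(X)=\D^a_\square(\ri^+_X/\pi)^\varphi$, with unit $1$, and $\M(X)_\omega$ for its discrete objects. These categories satisfy v-hyperdescent, and $\M$ is a 6-functor formalism \cite[Proposition 3.9.13]{Man22}. For $E\in\Det(X,\Fp)^\oc$ we put $E_\ri=E\otimes\ri^{+a}_X/\pi$. Since $\pi\mid p$, on affinoid perfectoid spaces we can and do compute $\M$ in characteristic $p$.

\subsection{The Solution Functor}

\begin{definition}
For $N\in\M(X)$ let $\Sol(N)\in\D(X_v,\Fp)$ be the hypersheaf $Y\mapsto\Hom_{\M(Y)}(1,N|_Y)$.
\end{definition}

The functor $\Sol$ is lax symmetric monoidal and commutes with pullback. By base-change in $\M$, it commutes with pushforward along proper bdcs maps.

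\begin{lemma}\label{lem:sol}
\begin{enumerate}
\item For $E\in\Det(X,\Fp)^\oc$ we have $E\isoto\Sol(E_\ri)$, and this induces $\Hom(E_\ri,N)\isoto\Hom(E,\Sol N)$ for all $N\in\M(X)$.
\item $\Sol$ preserves colimits and takes values in $\DP(X,\Fp)$. It sends discrete objects to overconvergent ones.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (i) is the full faithfulness in \cite[Theorem 3.9.23]{Man22}, applied to each $Y$. The second claim is v-local. On a std space the overconvergent étale complexes are generated under shifts and colimits by $\Fp$ \cite[Lemma 3.9.18]{Man22}, and for $E=\Fp$ the claim is the definition of $\Sol$.

On a std space $\Hom(1,-)$ preserves colimits \cite[Lemma 3.9.5]{Man22}. If $S=\varprojlim S_i$ is a cofiltered limit of std spaces over $S_0$, then $N|_S=\varinjlim N|_{S_i}$ as $\varphi$-modules on $S_0$, because solid base-change commutes with filtered colimits of rings. So $\Sol(N)$ is finitary and $\Sol$ preserves colimits.

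The map $g\colon P_S\to S$ is $p$-cohomologically smooth \cite[Theorem 3.10.17]{Man22}. Hence $g_*1=(g_*\Fp)_\ri=1\oplus1\tw{-1}$ by \cite[Corollary 3.9.24]{Man22}. By the projection formula in $\M$, every $N$ satisfies the projective line formula with respect to $h_\ri$. Applying $\Sol$ gives the same formula for $\Sol(N)$. Finally, discrete almost modules over $C^+/\pi$ and over $\ri_C/\pi$ are the same, which gives overconvergence.
\end{proof}

\begin{lemma}\label{lem:conservative}
$\Sol$ is conservative on $\M(X)_\omega$.
\end{lemma}

\begin{proof}
A discrete almost module vanishes if its pullbacks to all rank one geometric points do. So let $X=\Spa(C,\ri_C)$, with maximal ideal $\mm\subseteq\ri_C$, and suppose that $\Sol(N)=0$.

Let $Y=\Spa(R,R^+)$ be either $X$ or the perfectoid disc $B$ over $X$ with coordinate $t$. In both cases $\M(Y)$ is the category of solid almost $\varphi$-modules over $R^+/\pi$ \cite[Theorem 1.2.1]{Man22}. By \cite[Lemma 3.9.2]{Man22}, $N|_Y$ lifts uniquely to a $\pi$-complete $\varphi$-module over $R^{+a}$. Let $\tilde N_Y$ be the underlying complex of almost elements of this lift. It is derived $\pi$-complete and has an invertible semilinear $\varphi$. By \cite[Lemma 3.9.4]{Man22},
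\[
\Gamma(Y,\Sol N)=(\tilde N_Y[1/\pi])^{\varphi=1}.
\]

For a pseudouniformizer $\varpi\in C$ we have
\[
\varpi\ri_C\otimes\tilde N_Y=\varprojlim_k(\varpi\ri_C/\varpi^k\ri_C)\otimes\tilde N_Y ,
\]
and $\varphi$ is nilpotent on each term of the limit. Hence $\varphi-1$ is invertible on the limit, and therefore on the colimit $\mm\otimes\tilde N_Y$ over all $\varpi$. We obtain
\[
\Gamma(Y,\Sol N)=T_Y^{\varphi=1},\qquad T_Y=\tilde N_Y\otimes_{\ri_C}C/\mm .
\]

Tensoring with $C/\mm$ inverts almost isomorphisms and $\pi$-completion maps. As $N$ is discrete, this gives $T_B=T_X[t^{1/p^\infty}]$. This complex has the $\varphi$-stable summand $\bigoplus_{i\in\mathbb Z}T_X\,t^{p^i}$, on which $\varphi$ maps the $i$-th term isomorphically to the next one. On the cohomology of this summand, $\varphi-1$ is injective with cokernel $H^*(T_X)$. So $\Gamma(B,\Sol N)=0$ forces $T_X=0$. Then $(\mm\otimes\tilde N_X/\pi)[1]=T_X/\pi=0$, which means $N=0$.
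\end{proof}

\subsection{The Riemann--Hilbert Equivalence}

\begin{proposition}\label{prop:leftadjoint}
$\Sol\colon\M(X)\to\DP(X,\Fp)$ has a left adjoint $\RH$. It is symmetric monoidal, commutes with pullback and extends $E\mapsto E_\ri$.
\end{proposition}

\begin{proof}
First let $X=S$ be std, and choose a map to $\Spd\Qp$. Let $M(U)$ be one of the generators, and let $a\colon U\to S$ be the structure map. As $a$ is $p$-cohomologically smooth, the functor $a^*$ on $\M$ has the left adjoint $a_\sharp=a_!(a^!1\otimes-)$. This adjoint satisfies base-change and the projection formula \cite[\S3.8]{Man22}. By \eqref{eq:rep},
\[
\Hom(M(U),\Sol N)=\Gamma(U,\Sol N)=\Hom(a_\sharp1,N).
\]
Since the $M(U)$ generate, $\RH$ exists and $\RH(M(U))=a_\sharp1$.

Both $M(U)$ and $a_\sharp1$ commute with base-change, together with their tautological sections over $U$. So $\RH$ commutes with pullback between std spaces, and the left adjoints glue to a left adjoint on any $X$.

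As a left adjoint of a lax symmetric monoidal functor, $\RH$ is oplax symmetric monoidal. It suffices to check that the structure maps are isomorphisms on generators. There this follows from
\[
M(U)\htimes M(U')=L\,\Fp[U\times_SU']=M(U\times_SU')
\]
and $a_\sharp1\otimes a'_\sharp1=(a\times a')_\sharp1$. The last claim, which includes $\RH(\Fp)=1$, is Lemma~\ref{lem:sol}(i).
\end{proof}

\begin{lemma}\label{lem:ocgen}
Let $S$ be std over $\Spd\Qp$. Then $\DP(S,\Fp)^\oc$ is generated under colimits by the objects $g_*E$ with $d\ge0$ and $E\in\Det(P_S^d,\Fp)^\oc$.
\end{lemma}

\begin{proof}
The object $g_*E_\ri$ is discrete \cite[Lemma 3.3.10, Remark 3.3.11]{Man22}, so $g_*E=\Sol(g_*E_\ri)$ is overconvergent. All categories involved are presentable and $g_*$ preserves colimits. So it suffices to show that an overconvergent $H\in\DP(S,\Fp)$ with $\Hom(g_*E,H)=0$ for all $d$ and $E$ is zero.

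Let $\lambda$ be the map from the v-site to the quasi-pro-étale site of $P_S^d$, and put $E=\lambda^*\lambda_*g^*H$. By Proposition~\ref{prop:descent}(ii) the cohomology sheaves of $E$ are étale. Moreover, the counit $E\to g^*H$ is an isomorphism on sections over every std space that is quasi-pro-étale over $P_S^d$. In particular $E$ lies in $\Det(P_S^d,\Fp)^\oc$. By Corollary~\ref{cor:duality} the counit is zero. So $H$ has no sections on these std spaces, hence none on any $U$ étale over $P_S^d$. By Theorem~\ref{thm:t}, $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RH}]
By Proposition~\ref{prop:leftadjoint} only the equivalence remains. By descent we may assume that $X=S$ is std over $\Spd\Qp$.

The proof of Lemma~\ref{lem:triangle} also works in $\M$, with the classes $h_\ri$ and $\delta_\ri$. Indeed, it uses only base-change for $g$, the projective line formula and \eqref{eq:diag}. The projective line formula in $\M$ was shown in Lemma~\ref{lem:sol}. The isomorphism \eqref{eq:diag} is the projection formula for $\Delta$, and $(\Delta_*\Fp)_\ri=\Delta_*1$, as one sees on std spaces. So in $\M$, too, $g_*\tw d$ is left adjoint to $g^*$, with the iterated trace as counit. The functor $\Sol$ carries this trace to the trace in $\DP$, since both are defined by the decomposition $(1,h)$.

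Let $E\in\Det(P_S^d,\Fp)^\oc$, so that $\Sol(g_*E_\ri)=g_*E$. For $N\in\M(S)$ the functor $\Sol$ induces a commutative square
\[
\begin{array}{ccc}
\Hom(E_\ri,g^*N)&\isoto&\Hom(g_*E_\ri\tw d,N)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Hom(E,g^*\Sol N)&\isoto&\Hom(g_*E\tw d,\Sol N).
\end{array}
\]
The left vertical map is an isomorphism by Lemma~\ref{lem:sol}(i), so the right one is as well. This says that $\RH(g_*E)=g_*E_\ri$, which is discrete, and that the unit $g_*E\to\Sol\RH(g_*E)$ is an isomorphism.

Both $\RH$ and $\Sol$ preserve colimits. By Lemma~\ref{lem:ocgen}, $\RH$ therefore restricts to a fully faithful functor $\DP(S,\Fp)^\oc\to\M(S)_\omega$. Its right adjoint $\Sol$ is conservative by Lemma~\ref{lem:conservative}, so it is an equivalence.
\end{proof}

\end{document}
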